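\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Oh}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{D^{\mathrm{res}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\setlist{topsep=4pt,itemsep=2pt,parsep=0pt}
\title{Dynamic Steiner Tree and Steiner Forest\\ in $n^{\eps}$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2.5em}
\begin{abstract}
A Steiner tree connects a set of terminals in a weighted graph, and a Steiner forest connects a set of demand pairs. Giliberti, Hajiaghayi, Mahdavi, and Yang recently showed how to maintain a constant-factor approximate Steiner tree under edge insertions and deletions in $\Oh(n^{1/2+\zeta})$ amortized update time, for any fixed $\zeta>0$ and a fixed terminal set.

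We reduce the update time to $O(n^\eps)$ in the worst case, for any fixed $\eps>0$. Our algorithm is deterministic and has approximation ratio $2^{\poly(1/\eps)}$. It also solves Steiner forest, and it allows terminals or demands to be inserted and deleted. It answers cost queries in $O(1)$ time and lists a solution in $O(hn^\eps)$ time, where $h<n$ is the number of edges in an optimal solution. The main step is to stop primal--dual moat growing when $\Theta(B)$ active moats remain. The forest bought by then stays cheap throughout any $B$ further updates. What it leaves unconnected is a slowly changing instance with $O(B)$ demands, on which we recurse through a dynamic distance sparsifier.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In the \emph{Steiner forest problem} we are given a weighted undirected graph and a set of vertex pairs, called demands, and we seek the cheapest subgraph that connects every pair. \emph{Steiner tree} is the case in which all terminals must be connected to each other. Both problems are NP-hard. The classical $2$-approximations use a minimum spanning tree of the terminal metric for Steiner tree~\cite{KMB81} and primal--dual moat growing for Steiner forest~\cite{AKR95,GW95}. Later work lowered both ratios~\cite{BGRS13,AGH25,GT25}. We study these problems when the graph changes over time.

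The two extreme cases of Steiner tree are well understood in this setting. If every vertex is a terminal, we have dynamic minimum spanning tree, which admits deterministic $n^{o(1)}$ worst-case update time~\cite{NSW17,CGL20}. If there are two terminals, we have a dynamic distance problem, for which Haeupler, Long, and Saranurak (HLS)~\cite{HLS24} obtain a constant approximation in $O(n^\eps)$ worst-case update time. For arbitrary terminal sets, the first constant approximation with sublinear update time is due to Giliberti, Hajiaghayi, Mahdavi, and Yang (GHMY)~\cite{GHMY26}. It takes $\Oh(n^{1/2+\zeta})$ amortized time, which is much slower than either extreme. This raises a question:

\begin{center}
\emph{Can a constant-factor approximate Steiner tree be maintained\\ as quickly as a constant-factor approximate distance?}
\end{center}

\paragraph{Our Contribution.} We match the HLS bound for distances, and we do so for Steiner forest.

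\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex undirected graph with polynomially bounded edge weights, and let $M$ be a set of demands. Edges and demands may be inserted and deleted, and initially there are $m_0$ edges and $p_0$ demands. For every fixed $0<\eps<1$, a deterministic algorithm maintains a $2^{\poly(1/\eps)}$-approximate Steiner forest in $O(n^\eps)$ worst-case time per update, after $O((m_0+p_0+n)n^\eps)$ initialization time. A cost query takes $O(1)$ time. Reporting the forest takes $O(hn^\eps)$ time, where $h<n$ is the number of edges in an optimal forest.
\end{theorem}

\begin{corollary}\label{cor:tree}
For every fixed $0<\eps<1$, a $2^{\poly(1/\eps)}$-approximate Steiner tree can be maintained deterministically under edge and terminal updates in $O(n^\eps)$ worst-case update time. Initialization takes $O((m_0+n)n^\eps)$ time, a cost query takes $O(1)$ time, and reporting takes $O(hn^\eps)=O(n^{1+\eps})$ time, where $h$ is the number of edges in an optimal tree.
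\end{corollary}

Compared with~\cite[Theorem~1.1]{GHMY26}, the exponent falls from $1/2+\zeta$ to an arbitrarily small constant, and the bound holds for each update. The terminals may change, and the reporting time scales with the size of an optimal solution. The ratio has the same form as theirs. For Steiner forest under edge updates, we know of no earlier constant approximation with sublinear update and query time. Theorem~\ref{thm:full} gives explicit parameters.

Our constant is large, so we do not subsume the insertion-only algorithm of~\cite{GHMY26}, which is slower but has a much smaller ratio. We also prove no lower bound. With a single demand, however, our data structure is a distance oracle, so a constant ratio with $n^{o(1)}$ update time would improve on~\cite{HLS24}.

\subsection{Technical Overview}

\subsubsection{Baselines}
A dynamic distance sparsifier maintains a graph of size $O(kn^\eps)$ that preserves the distances among $k$ terminals up to a constant factor. Solving the problem statically on this graph takes $\Oh(kn^\eps)$ time, which is fast only for small $k$.

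GHMY make $k$ small by working in phases of $B$ updates. They compute a tree at the start of a phase. After each update, a dynamic program chooses which parts of it to retain, and the resulting $O(B)$ pieces are reconnected on a sparsifier. Balancing the rebuilding cost, about $n/B$, against the reconnection cost, about $B$, gives the square root. One would like to solve the reconnection problem recursively. The obstacle, which they point out, is that one update may change $\Omega(B)$ of the vertices to be reconnected.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Method & Problem & Approximation & Update time & Cost query\\
\midrule
Sparsifier~\cite{HLS24} + static algorithm & forest & $O_\eps(1)$ & $O(n^\eps)$ worst case & $\Oh(kn^\eps)$\\
GHMY~\cite{GHMY26} & tree & $O_\eps(1)$ & $\Oh(n^{1/2+\eps})$ amortized & $O(1)$\\
\midrule
This work & forest & $O_\eps(1)$ & $O(n^\eps)$ worst case & $O(1)$\\
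\bottomrule
\end{tabular}
\caption{Deterministic fully dynamic algorithms for instances with $k$ terminals.}
\end{table}

\subsubsection{A recursive framework}
We keep the GHMY plan of retaining part of a static solution and reconnecting the pieces on a sparsifier. We change how the retained part is chosen and how the remaining task is represented.

\paragraph{Choosing the retained forest in advance.}
We run moat growing and stop as soon as at most $4B$ moats are active. The forest $F$ bought so far is paid for by the total growth of the moats. Any $B$ updates touch at most $2B$ vertices. The active moats at any moment are disjoint, so at least half of them contain no touched vertex. Those moats remain a valid lower bound for the updated instance. Hence $w(F)=O(\OPT)$ throughout the phase, whatever the updates are, and $F$ changes only when one of its own edges is deleted.

\paragraph{Residual demands.}
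We extend $F$ to a spanning forest of $F\cup M$, viewing each demand as an edge. The demands used in this extension are \emph{residual}, and connecting them suffices to complete $F$ to a solution. There are only $O(B)$ of them. They form a subset of $M$, so their optimum is at most $\OPT$. Most importantly, an update changes only $O(1)$ of them. The residual instance is therefore a dynamic Steiner forest instance in its own right. This is one reason to work with forests even when the input asks for a tree.

\paragraph{Recursion.}
For an instance of size $N$ we take $B\approx N/n^\gamma$, so rebuilding costs about $n^\gamma$ per update. A sparsifier with overhead $n^\eta$ turns the residual instance into one of size about $Nn^{\eta-\gamma}$. After $O(1/\gamma)$ levels, the instance is small enough to solve from scratch. Each level multiplies the number of updates by $O(n^\eta)$, while the rebuilding cost $n^\gamma$ enters only additively. Taking $\eta=\Theta(\gamma^2)$ gives update time $n^{O(\gamma)}$.

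\paragraph{Reporting.}
Expanding a solution from a sparsifier into paths of $G$ can be slow, because many long paths may overlap. We therefore report from a version of $G$ in which about $\OPT/h$ has been added to every weight. There, any approximate solution uses $O(h)$ edges, even counting repetitions.

\subsection{Related Work}

\paragraph{Edge updates.}
The closest work is~\cite{GHMY26}. Before it, Bergamaschi et al.~\cite{BHP21} gave a randomized $(2+\eps)$-approximation for Steiner tree in unweighted graphs with update time $O(n^{1.529}+k^2n^{1+o(1)})$.

\paragraph{Terminal updates and recourse.}
For a fixed graph, \L{}\k{a}cki et al.~\cite{LOP15} maintain an approximate Steiner tree under terminal updates in sublinear time. Other work bounds the number of changes to the solution, for trees~\cite{IW91,GK14} and for forests~\cite{LMST26}. Gupta and Kumar~\cite{GK14} compare the number of valid moats with the number invalidated by terminal deletions, and our lower bound on the optimum is related in spirit.

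\paragraph{Distance oracles and sparsifiers.}
We use the sparsifier and oracle of~\cite{HLS24} as black boxes. Kyng, Meierhans, and Probst Gutenberg~\cite{KMG24} give counterparts with subpolynomial stretch and update time. The evidence in~\cite{ABF23} that constant stretch needs polynomial time assumes the 3SUM conjecture, which has since been refuted~\cite{AV26}.

\paragraph{Borrowed techniques.}
Moat growing and its degree-counting analysis are from~\cite{AKR95,GW95}, and our implementation simplifies the edge splitting of Cole et al.~\cite{CHLP01}. Recursion on vertex sparsifiers appears in~\cite{CGH20,KMG24}. Rebuilding in the background is classical~\cite{Ove83}, as is combining two edge costs into one~\cite{MRS98}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model and states the results we cite. Section~\ref{sec:moat} analyzes truncated moat growing. Section~\ref{sec:dynamic} gives the dynamic algorithm and its analysis.

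\section{Preliminaries}\label{sec:prelim}

\subsection{Model and Assumptions}

\paragraph{Instances and updates.}
An \emph{instance} $(Q,D)$ consists of a weighted undirected graph $Q$ and a set $D$ of \emph{demands}, each a pair of distinct vertices. The ends of the demands are the \emph{terminals}. A \emph{solution} is an edge set that connects the two ends of every demand. We write $\OPT(Q,D)$ for the least weight of a solution. It is $\infty$ if there is none, and otherwise the instance is \emph{feasible}.

The input instance is $(G,M)$, on a fixed set of $n$ vertices. An update inserts or deletes one edge or one demand. A weight change is a deletion followed by an insertion, and a reinserted edge counts as a new edge. As in~\cite{GHMY26}, the number of updates is polynomial in $n$.

\paragraph{Weights.}
Input weights lie in $[1,W]$, where $W=n^{O(1)}$ is an integer and the exponent is regarded as an absolute constant. Rounding weights up at most doubles them. We therefore assume integer weights until the proof of Theorem~\ref{thm:full}. Put $\Lambda=nW$, so that $\OPT(G,M)<\Lambda$ whenever $(G,M)$ is feasible.

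\paragraph{Notation.}
We write $d_Q$ for distance in $Q$, and $\delta(S)$ for the set of edges with exactly one end in $S$. The \emph{size} of $(Q,D)$ is $|E(Q)|+|D|$. Auxiliary graphs may have parallel edges. Constants in time bounds may depend on $\eps$, and $\Oh$ hides factors polylogarithmic in $n$. We assume that $n$ exceeds a constant depending on $\eps$, since smaller inputs can be solved from scratch.

\paragraph{Maintained output.}
As in~\cite{GHMY26}, an update refreshes a stored cost, and the edges of a solution are computed on request. Maintaining a $\beta$-approximate forest means that the stored cost $\hat c$ and the reported solution $F$ satisfy $w(F)\le\hat c\le\beta\OPT(G,M)$. If $(G,M)$ is infeasible, the algorithm says so.

\subsection{Algorithmic Primitives}
In the next three theorems, $Q$ is a graph on a fixed set of $\nu$ vertices, where $n\le\nu\le n^2$. It starts without edges and undergoes insertions and deletions of edges with positive integer weights bounded by a fixed polynomial in $n$. All three algorithms are deterministic. When parallel edges are present, we pass only the lightest to the algorithm. This takes $O(\log n)$ time and at most two operations per update.

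\begin{theorem}[{\cite[Theorem~13.1]{HLS24}}, worst-case version]\label{thm:sparsifier}
Fix $0<\eta<1$, and let $T\subseteq V(Q)$ be an initially empty set undergoing insertions and deletions. One can maintain $q=2^{O(1/\eta)}$ explicit graphs $H_1,\dots,H_q$, each of size $O((|T|+1)n^\eta)$ with positive integer weights. Initialization takes $O(\nu n^\eta)$ time, and each operation takes $O(n^\eta)$ worst-case time. After every operation the algorithm specifies one of these graphs, $H$, which contains $T$ and satisfies
\[
d_Q(u,v)\le d_H(u,v)\le\rho\, d_Q(u,v)\qquad(u,v\in T),
\]
where $\rho=2^{\poly(1/\eta)}$.
\end{theorem}

We call $H_1,\dots,H_q$ the \emph{candidates} and $H$ the \emph{current} candidate. The time bound implies that an operation changes $O(n^\eta)$ edges of the candidates. The original statement has $n^{O(\theta)}$ overheads for a parameter $\theta$, and allows distances to shrink by a factor $\alpha_{\rm low}=2^{\poly(1/\theta)}$. The form above follows by taking $\theta$ to be a small multiple of $\eta$ and multiplying the candidates' weights by $\lceil\alpha_{\rm low}\rceil$.

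\begin{theorem}[{\cite[Theorem~1.1 and the remark following it]{HLS24}}]\label{thm:oracle}
Fix $0<\eta<1$. With $O(\nu n^\eta)$ initialization time and $O(n^\eta)$ worst-case update time, one can support the following query. Given distinct connected vertices $u,v$, return a simple $u$--$v$ path $P$ of weight at most $\rho\,d_Q(u,v)$ in $O(|P|n^\eta)$ time, where $\rho=2^{\poly(1/\eta)}$.
\end{theorem}

We use one constant $\rho\ge1$ for both theorems.

\begin{theorem}[\cite{NSW17,CGL20}]\label{thm:msf}
A minimum spanning forest (MSF) of $Q$ can be maintained explicitly with $\nu^{1+o(1)}$ initialization time and $n^{o(1)}$ worst-case update time.
\end{theorem}

We break ties by a fixed order on vertex pairs. The MSF is then unique, and an update removes at most one of its edges and adds at most one.

\subsection{Terminal Metrics and Estimates}
The usual tour argument shows that terminal distances determine the optimum up to a factor of two.

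\begin{lemma}\label{lem:tour}
Let a forest $F$ be a solution of $(Q,D)$. In linear time one can find a set $P$ of terminal pairs such that the graph with edge set $P$ connects every demand and $\sum_{uv\in P}d_Q(u,v)\le2w(F)$. Consequently, if $d_{Q'}(u,v)\le\beta\,d_Q(u,v)$ for all terminals $u,v$, then $\OPT(Q',D)\le2\beta\OPT(Q,D)$.
\end{lemma}
\begin{proof}
Walk around each tree of $F$, using every edge twice, and list its terminals in order of first visit. Let $P$ consist of the consecutive pairs. For the second claim, take $F$ optimal and replace each pair in $P$ by a shortest path in $Q'$.
\end{proof}

Our recursion also runs on candidates that are not current, and those instances may be infeasible. To treat all instances alike, we call a number $c$ an \emph{$\alpha$-estimate} for $(Q,D)$ if
\[
\min\{\OPT(Q,D),\Lambda\}\le c\le\alpha\OPT(Q,D).
\]
The \emph{completion} $Q^+$ is obtained from $Q$ by lowering every weight above $\Lambda$ to $\Lambda$, and adding an edge $uv$ of weight $\Lambda$ for each demand $uv\in D$.

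\begin{lemma}\label{lem:completion}
The instance $(Q^+,D)$ is feasible, and every $\alpha$-estimate for it is an $\alpha$-estimate for $(Q,D)$.
\end{lemma}
\begin{proof}
The added edges form a solution, and $\OPT(Q^+,D)\le\OPT(Q,D)$. A solution in $Q^+$ of weight below $\Lambda$ uses no added or lowered edge, so it is a solution in $Q$ of the same weight. Hence $\min\{\OPT(Q^+,D),\Lambda\}=\min\{\OPT(Q,D),\Lambda\}$.
\end{proof}

\section{Truncated Moat Growing}\label{sec:moat}
This section constructs the forest that we retain during a phase. Fix an instance $(Q,D)$. A vertex set is \emph{active} if it contains exactly one end of some demand, and \emph{closed} otherwise. The closed sets are the unions of components of the demand graph $(V(Q),D)$. In particular, unions and differences of closed sets are closed.

An instance $(Q',D')$ on the same vertices is \emph{$B$-close} to $(Q,D)$ if some set $X$ of at most $2B$ vertices contains both ends of every edge in $E(Q')\setminus E(Q)$ and of every demand in $D\setminus D'$. Common edges have the same weight in both graphs. Any $B$ updates lead to a $B$-close instance.

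\begin{theorem}\label{thm:moat}
Let $(Q,D)$ be a feasible instance of size $N$ with positive integer weights, and let $B\ge0$ be an integer. In $O(N\log^2N)$ time one can compute a forest $F\subseteq E(Q)$ such that
\begin{enumerate}[label=(\roman*)]
\item at most $4B$ components of $(V(Q),F)$ are active, and
\item $w(F)\le8\OPT(Q',D')$ for every instance $(Q',D')$ that is $B$-close to $(Q,D)$.
\end{enumerate}
In particular, for $B=0$ the forest $F$ is an $8$-approximate solution of $(Q,D)$.
\end{theorem}

\paragraph{Growth.}
We build a forest $A$, initially empty, whose components are called \emph{moats}. Every vertex set $S$ has a variable $y_S$, initially zero. Put $\ell(v)=\sum_{S\ni v}y_S$. An edge $uv$ is \emph{ready} if its ends lie in different moats and $\max\{\ell(u),\ell(v)\}\ge w(uv)$. While more than $4B$ moats are active, we do the following. If some edge is ready, we add it to $A$, and no time passes. Otherwise time advances, and $y_S$ grows at unit rate for every active moat $S$, until an edge becomes ready. By feasibility, every active moat has an edge leaving it, so the process ends.

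Let $\tau^*$ be the stopping time, and let $a(\tau)$ be the number of active moats at time $\tau$. Whenever time is advancing, $a(\tau)>4B$. The total growth is
\[
Y=\sum_Sy_S=\int_0^{\tau^*}a(\tau)\,d\tau.
\]
For an edge $e=uv$, put $y(e)=\sum_{S:e\in\delta(S)}y_S$. As long as $u$ and $v$ lie in different moats, $y(e)=\ell(u)+\ell(v)$ and neither term exceeds $w(e)$. Once they lie in the same moat, $y(e)$ stops growing. Therefore
\begin{equation}\label{eq:load}
y(e)\le2w(e)\quad\text{for all }e\in E(Q),\qquad y(e)\ge w(e)\quad\text{for all }e\in A.
\end{equation}

\paragraph{Pruning.}
Root each tree $K$ of the final forest $A$. If $K$ is active, choose as root an end of a demand whose other end is outside $K$. Otherwise choose any root. For $e\in A$, let $V_e$ be the set of vertices below $e$. The output is
\[
F=\{e\in A: V_e\text{ is active}\}.
\]

We will use the following decomposition twice. Let $S$ be the vertex set of a subtree of $K$, and let $e_1,\dots,e_p$ be the edges of $K$ that lead down out of $S$. If $S$ contains the root, put $U=K$. Otherwise put $U=V_{e_0}$, where $e_0$ is the edge that leads up out of $S$. Then we have the disjoint union
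\begin{equation}\label{eq:decomp}
U=S\sqcup V_{e_1}\sqcup\dots\sqcup V_{e_p}.
\end{equation}
If all but one of the sets in~\eqref{eq:decomp} are closed, then so is the remaining one.

\begin{lemma}\label{lem:components}
At most $4B$ components of $F$ are active.
\end{lemma}
\begin{proof}
Apply~\eqref{eq:decomp} to a component $S$ of $F$. No edge leaving $S$ is in $F$, so $V_{e_1},\dots,V_{e_p}$ are closed, and so is $V_{e_0}$ if $e_0$ exists. Thus $S$ is closed unless it contains the root of an active tree of $A$. By the stopping rule there are at most $4B$ such trees.
\end{proof}

\begin{lemma}\label{lem:upper}
$w(F)\le2Y$.
\end{lemma}
\begin{proof}
We first show that no closed set $S$ that was a moat at some time has $|\delta(S)\cap F|=1$. Suppose that $\delta(S)\cap F=\{e\}$. The set $S$ spans a subtree of $A$, so~\eqref{eq:decomp} applies.

If $e=e_0$, then $S$ and $V_{e_1},\dots,V_{e_p}$ are closed. Hence $V_{e_0}$ is closed, contradicting $e\in F$.

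Now let $e=e_i$ with $i\ge1$. We claim that $U$ is closed. If $e_0$ exists, this holds because $e_0\notin F$. If $S$ contains the root of $K$ and $K$ were active, the choice of root would make $S$ active, so $U=K$ is closed in this case too. Thus all sets in~\eqref{eq:decomp} other than $V_{e_i}$ are closed. Hence $V_{e_i}$ is closed, again a contradiction.

Fix a time $\tau$ and contract the moats at that time. Since moats are subtrees of $A$, the edges of $F$ between different moats form a forest. Discard its isolated nodes. The average degree is at most two, and every closed node has degree at least two. So the degrees of the active nodes sum to at most $2a(\tau)$. By~\eqref{eq:load},
\[
w(F)\le\sum_{e\in F}y(e)=\int_0^{\tau^*}\sum_{S\text{ active moat at }\tau}|\delta(S)\cap F|\,d\tau\le2Y.\qedhere
\]
\end{proof}

The next lemma is where stopping early matters.

\begin{lemma}\label{lem:lower}
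If $(Q',D')$ is $B$-close to $(Q,D)$, then $Y\le4\OPT(Q',D')$.
\end{lemma}
\begin{proof}
Let $X$ witness closeness, and let $\mathcal U$ be the family of sets $S$ with $y_S>0$ and $S\cap X=\varnothing$. The active moats at any time are disjoint, so at most $2B$ of them meet $X$. Since $a(\tau)>4B$ whenever time advances,
\[
\sum_{S\in\mathcal U}y_S\ge\int_0^{\tau^*}\bigl(a(\tau)-2B\bigr)\,d\tau\ge\frac Y2.
\]
Let $F'$ be a solution of $(Q',D')$, and let $S\in\mathcal U$. Some demand of $D$ has exactly one end in $S$. That end is not in $X$, so the demand belongs to $D'$. Hence $F'$ has an edge leaving $S$. This edge also has an end outside $X$, so it belongs to $Q$. By~\eqref{eq:load},
\[
\sum_{S\in\mathcal U}y_S\le\sum_{e\in F'\cap E(Q)}y(e)\le2w(F').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moat}]
Lemma~\ref{lem:components} gives (i), and Lemmas~\ref{lem:upper} and~\ref{lem:lower} give (ii). It remains to bound the running time. We ignore vertices that lie on no edge or demand.

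Each moat keeps a heap of the pairs $(u,e)$ in which $u$ is a vertex of the moat and $e$ is an edge at $u$. The key of $(u,e)$ is $w(e)-\ell(u)$. All keys in one heap fall at the same rate, so we store them relative to a common offset that is updated lazily. A global priority queue records when the least key of each moat reaches zero. When a key reaches zero, we remove the pair, and we add $e$ to $A$ if its ends lie in different moats. There are $O(N)$ such events, all at integer times.

Each moat also keeps its vertices, its demand ends, and the number of demands with exactly one end in it. To merge two moats, we move the contents of the smaller into the larger, measuring size by the number of vertices, pairs, and demand ends ever assigned to a moat. Scanning the moved demand ends updates the count. Each item moves $O(\log N)$ times, at cost $O(\log N)$ per move.

For pruning, number the vertices in preorder, so that each $V_e$ is an interval. In one bottom-up pass, compute the least and greatest number of a vertex that forms a demand with a vertex of $V_e$. The set $V_e$ is active exactly when one of these numbers lies outside its interval.
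\end{proof}

\section{Fully Dynamic Algorithm}\label{sec:dynamic}
We describe the data structure in Section~\ref{sec:algorithm} and establish its invariants in Section~\ref{sec:residual}. Sections~\ref{sec:approx}, \ref{sec:report}, and~\ref{sec:time} treat approximation, reporting, and running time.

\subsection{Algorithm}\label{sec:algorithm}

\paragraph{Parameters.}
Fix $0<\gamma<1$ and put $\eta=\gamma^2/5$. Let $q$ and $\rho$ be the constants of Theorems~\ref{thm:sparsifier} and~\ref{thm:oracle}. Choose an integer $s=O(n^\eta)$ such that, for every $K\ge1$, each candidate has at most $K(s-1)$ edges whenever $|T|\le2K$. Define
\[
K_0=n,\qquad N_j=sK_j,\qquad B_j=4\lceil N_j/n^\gamma\rceil,\qquad K_{j+1}=5B_j,
\]
and let $L$ be the first index with $N_L\le n^\gamma$. For $j<L$ and large $n$,
\[
N_{j+1}\le40sN_j/n^\gamma\le N_jn^{-\gamma/2}.
\]
Put $\nu=2N_0=O(n^{1+\eta})$. Then $n\le\nu\le n^2$, and so $L\le4/\gamma$.

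Level $j\in\{0,\dots,L\}$ has two types of structure, $\cS_j$ and $\cP_j$. Each starts from an empty instance, accepts updates, and holds an estimate.

\paragraph{Sparsifying structures.}
An $\cS_j$ accepts an instance $(Q,D)$ with at most $K_j$ demands, at most $\nu$ vertices, and weights at most $\Lambda$. It runs Theorem~\ref{thm:sparsifier} on $Q$, with $T$ equal to the terminal set of $D$. For every candidate $H_i$ it keeps a separate $\cP_j$ on $(H_i,D)$, treating a terminal absent from $H_i$ as an isolated vertex. After each update it forwards the net changes to these instances, deletions first, so their sizes never exceed $N_j$. Its estimate is twice the estimate of the $\cP_j$ for the current candidate.

\paragraph{Peeling structures.}
A $\cP_j$ accepts an instance $(Q,D)$ of size at most $N_j$. At most $\nu$ vertices lie on an edge or demand, and a dictionary renames them into $\{1,\dots,\nu\}$. The structure works with $(Q^+,D)$. A demand and its added edge are inserted or deleted together, as one update.

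A $\cP_L$ applies Theorem~\ref{thm:moat} to $(Q^+,D)$ with $B=0$ after every update, and holds the weight of the result. For $j<L$, a $\cP_j$ consists of two \emph{copies}. Each copy stores
\begin{itemize}
\item its own version of $(Q^+,D)$, which may lag behind the true one;
\item a \emph{retained forest} $F\subseteq E(Q^+)$ and its weight;
\item an MSF of $F\cup D$, in which edges of $F$ have weight $1$ and demands have weight $2$; and
\item an $\cS_{j+1}$ on $(Q^+,\res)$, where $\res$ is the set of demands in that MSF.
\end{itemize}
The estimate of a copy is $w(F)$ plus the estimate of its $\cS_{j+1}$. Algorithm~1 gives its two operations.

\begin{center}
\begin{minipage}{\linewidth}\small
\hrule\vspace{4pt}
\textbf{Algorithm 1}\ One copy inside $\cP_j$, for $j<L$
\vspace{4pt}\hrule\vspace{2pt}
\begin{enumerate}[label=\arabic*:,itemsep=1pt]
\item \textbf{procedure} \textsc{Rebuild}()
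\item \quad Delete all demands from $\cS_{j+1}$.
\item \quad Apply Theorem~\ref{thm:moat} to $(Q^+,D)$ with $B=B_j$.
\item \quad Replace $F$ by the resulting forest, edge by edge, in the MSF structure. Forward nothing to $\cS_{j+1}$.
\item \quad Insert the demands of the new set $\res$ into $\cS_{j+1}$.
\medskip
\item \textbf{procedure} \textsc{Process}(update)
\item \quad Apply the update to $(Q^+,D)$, and forward any edge change to $\cS_{j+1}$.
\item \quad If the update deletes an edge of $F$, remove that edge from $F$.
\item \quad Apply the changes in $F$ and $D$ to the MSF structure.
\item \quad Forward the net changes in $\res$ to $\cS_{j+1}$, deletions first.
\end{enumerate}
\vspace{2pt}\hrule
\end{minipage}
\end{center}

\paragraph{Schedule.}
Put $b=B_j/4$, and divide the updates received by $\cP_j$ into blocks of length $2b$. The two copies take turns \emph{serving}, one block at a time. The serving copy processes each update on arrival and supplies the estimate of $\cP_j$. The other copy puts arriving updates in a queue. It spreads one \textsc{Rebuild} evenly over the first $b$ updates of the block. During each of the remaining $b$ updates, it processes two updates from its queue. Initially $F=\varnothing$ in both copies, which we regard as a rebuild on the empty instance.

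\paragraph{Top level.}
Using Theorem~\ref{thm:msf}, we maintain a spanning forest $M^*$ of the demand graph of $M$. It has fewer than $n$ demands and changes by $O(1)$ demands per update. The instances $(G,M^*)$ and $(G,M)$ have the same terminals and the same solutions. We run one $\cS_0$ on $(G,M^*)$ and denote its estimate by $c$. We also maintain spanning forests of $G$ and of $G\cup M$. The input is feasible exactly when they have equally many edges.

\subsection{Maintaining the Residual Demands}\label{sec:residual}

\begin{lemma}\label{lem:schedule}
The serving copy of $\cP_j$ is always up to date. No copy processes more than $B_j$ updates without a rebuild.
\end{lemma}
\begin{proof}
In a block where it does not serve, a copy receives $2b$ updates and processes all of them after its rebuild. It is therefore up to date when the next block begins. It processes $2b$ more updates while serving and then rebuilds again, for a total of $4b=B_j$.
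\end{proof}

\begin{lemma}\label{lem:residual}
After each call to \textsc{Rebuild} or \textsc{Process}, a copy in $\cP_j$ satisfies:
\begin{enumerate}[label=(\roman*)]
\item $|\res|\le K_{j+1}$;
\item $\OPT(Q^+,D)\le w(F)+\OPT(Q^+,\res)$;
\item $w(F)\le8\OPT(Q^+,D)$ and $\OPT(Q^+,\res)\le\OPT(Q^+,D)$.
\end{enumerate}
Moreover, \textsc{Process} sends $O(1)$ updates to $\cS_{j+1}$, and \textsc{Rebuild} sends $O(B_j)$.
\end{lemma}
\begin{proof}
The edges of $F$ are acyclic and lighter than the demands, so the MSF is $F\cup\res$. Writing $\kappa$ for the number of components on the vertex set $\{1,\dots,\nu\}$, we get
\[
|\res|=\kappa(F)-\kappa(F\cup D).
\]

(i) A demand with ends in different components of $F$ joins two active components. Just after a rebuild there are at most $4B_j$ active components, by Theorem~\ref{thm:moat}(i), so $|\res|\le4B_j$. Removing an edge of $F$ or inserting a demand raises the displayed difference by at most one. Deleting a demand does not raise it. An update involves at most one step of the first two kinds. By Lemma~\ref{lem:schedule}, $|\res|\le5B_j=K_{j+1}$.

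(ii) The ends of every demand in $D$ are connected in $F\cup\res$. Thus $F$, together with any solution for $\res$, is a solution for $D$.

(iii) The edges and demands affected by one update have only two ends in total. By Lemma~\ref{lem:schedule}, the copy's instance is therefore $B_j$-close to the one on which it last rebuilt. Since then $F$ has only lost edges, so Theorem~\ref{thm:moat}(ii) gives the first inequality. The second holds because $\res\subseteq D$.

Finally, \textsc{Process} makes $O(1)$ changes to $F\cup D$, each of which changes at most two MSF edges. The bound for \textsc{Rebuild} follows from (i).
\end{proof}

By (i), every $\cS_{j+1}$ receives an instance within its stated limits. Completion keeps its weights at most $\Lambda$, so the weight bound needed for Theorem~\ref{thm:sparsifier} does not grow with the level.

\subsection{Approximation Analysis}\label{sec:approx}

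\begin{lemma}\label{lem:approx}
Put $\alpha_j=8(5\rho)^{L-j}$. After every update, each $\cP_j$ holds an $\alpha_j$-estimate for its instance, and each $\cS_j$ holds a $4\rho\alpha_j$-estimate for its instance.
\end{lemma}
\begin{proof}
We use downward induction on $j$. The claim for $\cP_L$ follows from Theorem~\ref{thm:moat} and Lemma~\ref{lem:completion}.

Assume the claim for $\cP_j$, and consider an $\cS_j$ on $(Q,D)$. Let $H$ be the current candidate, and let $c_H$ be the estimate for $(H,D)$. Lemma~\ref{lem:tour} gives $\OPT(Q,D)\le2\OPT(H,D)$ and $\OPT(H,D)\le2\rho\OPT(Q,D)$. Hence
\[
\min\{\OPT(Q,D),\Lambda\}\le2\min\{\OPT(H,D),\Lambda\}\le2c_H\le4\rho\alpha_j\OPT(Q,D),
\]
which is the claim for $\cS_j$.

Now assume the claim for $\cS_{j+1}$, and consider the serving copy of a $\cP_j$. It is up to date by Lemma~\ref{lem:schedule}. Let $c'$ be the estimate of its $\cS_{j+1}$. Lemma~\ref{lem:residual}(ii) gives
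\[
\min\{\OPT(Q^+,D),\Lambda\}\le w(F)+\min\{\OPT(Q^+,\res),\Lambda\}\le w(F)+c'.
\]
Lemma~\ref{lem:residual}(iii) gives
\[
w(F)+c'\le(8+4\rho\alpha_{j+1})\OPT(Q^+,D)\le5\rho\alpha_{j+1}\OPT(Q^+,D).
\]
Since $\alpha_j=5\rho\alpha_{j+1}$, Lemma~\ref{lem:completion} finishes the induction.
\end{proof}

Put $\alpha=4\rho\alpha_0=32\rho(5\rho)^L$. A feasible input has optimum below $\Lambda$, so the top-level estimate satisfies
\begin{equation}\label{eq:estimate}
\OPT(G,M)\le c\le\alpha\OPT(G,M).
\end{equation}

\subsection{Reporting a Forest}\label{sec:report}
For each power of two $\lambda\in[1,2\Lambda]$, let $G^\lambda$ be $G$ with $\lambda$ added to every weight. On each of these $O(\log n)$ graphs we maintain the oracle of Theorem~\ref{thm:oracle}, and the sparsifier of Theorem~\ref{thm:sparsifier} for the terminals of $M$. Let $H^\lambda$ be the current candidate for $G^\lambda$. If $M=\varnothing$, we report the empty forest. Otherwise, for a feasible input, we proceed as follows.
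\begin{enumerate}[label=(\arabic*)]
\item For each $\lambda$, apply Theorem~\ref{thm:moat} with $B=0$ to $(H^\lambda,M^*)$. Let $F^\lambda$ be the result, and let $z_\lambda$ be twice its weight in $H^\lambda$.
\item Choose the largest $\lambda$ with $z_\lambda\le128\rho c$. Convert $F^\lambda$ into a set $P$ of terminal pairs by Lemma~\ref{lem:tour}.
\item For each pair in $P$, obtain a path from the oracle for $G^\lambda$. Return a spanning forest of the union of these paths.
\end{enumerate}

\begin{lemma}\label{lem:report}
Suppose that $M\ne\varnothing$ and that $(G,M)$ has a solution $F^*$ with $h$ edges and weight at most $2\OPT(G,M)$. Then the procedure returns a solution of weight at most $128\rho^2c$ in $\Oh(hn^\eta)$ time.
\end{lemma}
\begin{proof}
Write $\OPT$ for $\OPT(G,M)$. By Theorem~\ref{thm:moat} and Lemma~\ref{lem:tour},
\[
z_\lambda\le16\OPT(H^\lambda,M^*)\le32\rho\OPT(G^\lambda,M).
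\]
Weights are at least one, so $1\le2\OPT/h\le2\Lambda$. Let $\lambda^*$ be the largest power of two not exceeding $2\OPT/h$. Then $\OPT(G^{\lambda^*},M)\le w(F^*)+\lambda^*h\le4\OPT$. By~\eqref{eq:estimate}, $z_{\lambda^*}\le128\rho c$. Thus step (2) finds a value $\lambda$, and $\lambda\ge\lambda^*>\OPT/h$.

The pairs in $P$ connect every demand, so the output is a solution. Counting repetitions, the paths have total weight in $G^\lambda$ at most
\[
\rho\sum_{uv\in P}d_{G^\lambda}(u,v)\le\rho\sum_{uv\in P}d_{H^\lambda}(u,v)\le\rho z_\lambda\le128\rho^2c.
\]
This also bounds their weight in $G$. Every edge of $G^\lambda$ weighs at least $\lambda$, so the paths contain at most $128\rho^2c/\lambda\le128\rho^2\alpha h$ edges, again counting repetitions. Step (3) therefore takes $\Oh(hn^\eta)$ time.

Every terminal lies on an edge of $F^*$, so there are at most $2h$ terminals. Each instance $(H^\lambda,M^*)$ thus has size $O(hn^\eta)$, and steps (1) and (2) also take $\Oh(hn^\eta)$ time.
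\end{proof}

\subsection{Running Time Analysis}\label{sec:time}

\begin{lemma}\label{lem:time}
The data structure can be initialized on the empty instance in $O(n^{1+2\eta})$ time. It handles each update in $n^{2\gamma+o(1)}$ worst-case time.
\end{lemma}
\begin{proof}
An $\cS_j$ contains $q$ structures of type $\cP_j$, and a $\cP_j$ with $j<L$ contains two of type $\cS_{j+1}$. The recursion therefore contains a constant number of structures. None of them is ever reinitialized, since \textsc{Rebuild} acts on its MSF and its $\cS_{j+1}$ only through ordinary updates. Each takes $O(\nu n^\eta)=O(n^{1+2\eta})$ time to set up. This also covers the top-level spanning forests and the $O(\log n)$ reporting structures, which have $n$ vertices each.

Let $t^{\cS}_j$ and $t^{\cP}_j\ge\log n$ be bounds on the worst-case update times of $\cS_j$ and $\cP_j$. Theorem~\ref{thm:moat} gives $t^{\cP}_L=\Oh(n^\gamma)$. An update to $\cS_j$ causes $O(1)$ sparsifier operations, and hence $O(n^\eta)$ updates to its structures of type $\cP_j$. Therefore
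\[
t^{\cS}_j=O\bigl(n^\eta\,t^{\cP}_j\bigr).
\]

Let $j<L$. By Lemma~\ref{lem:residual} and Theorem~\ref{thm:msf}, \textsc{Process} takes $n^{o(1)}+O(t^{\cS}_{j+1})$ time. An update to $\cP_j$ triggers at most three such calls. A \textsc{Rebuild} runs Theorem~\ref{thm:moat} on an instance of size at most $2N_j$, makes $O(N_j)$ MSF updates, and sends $O(B_j)$ updates to $\cS_{j+1}$. It takes $N_jn^{o(1)}+O(B_jt^{\cS}_{j+1})$ time in total. This work is spread over $B_j/4\ge N_j/n^\gamma$ updates. Pausing it is safe, because the rebuilding copy shares no state with the serving copy and its estimate is not read. Hence
\[
t^{\cP}_j\le n^{\gamma+o(1)}+O\bigl(t^{\cS}_{j+1}\bigr).
\]

Since $L$ is constant, the two recurrences give $t^{\cS}_0\le n^{\gamma+(L+1)\eta+o(1)}$. Moreover, $(L+1)\eta\le(4/\gamma+1)\gamma^2/5\le\gamma$. An input update causes $O(1)$ updates to $\cS_0$, plus $\Oh(n^\eta)$ work in the top-level spanning forests and the reporting structures.
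\end{proof}

\begin{theorem}[Parameterized version of Theorem~\ref{thm:main}]\label{thm:full}
Fix $0<\gamma<1$, put $\eta=\gamma^2/5$, and let $\rho=2^{\poly(1/\eta)}$ be the stretch in Theorems~\ref{thm:sparsifier} and~\ref{thm:oracle}. For weights in $[1,n^{O(1)}]$, a deterministic algorithm maintains a $2^{13}\rho^3(5\rho)^{4/\gamma}$-approximate Steiner forest under edge and demand updates, with
\begin{itemize}
\item $n^{2\gamma+o(1)}$ worst-case update time,
\item $(m_0+p_0+n)n^{2\gamma+o(1)}$ initialization time,
\item $O(1)$ time per cost query, and
\item $\Oh(hn^\eta)$ reporting time, where $h$ is the number of edges in any optimal forest.
\end{itemize}
\end{theorem}
\begin{proof}
Round the weights up, start from the empty instance, and insert the initial edges and demands one at a time. After each update, store $\hat c=128\rho^2c$. Lemma~\ref{lem:time} gives the update and initialization times.

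Let $F^*$ be optimal for the original weights, and let $\OPT'$ be the optimum for the rounded weights. Then $w(F^*)\le\OPT'$, and the rounded weight of $F^*$ is at most $2w(F^*)\le2\OPT'$. So Lemma~\ref{lem:report} applies to $F^*$. It gives the reporting time and shows that the reported forest has weight at most $\hat c$. Finally, by~\eqref{eq:estimate},
\[
\hat c\le128\rho^2\alpha\OPT'\le256\rho^2\alpha\,w(F^*)\le2^{13}\rho^3(5\rho)^{4/\gamma}w(F^*).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:tree}]
Theorem~\ref{thm:main} is the case $\gamma=\eps/3$. For Steiner tree, keep the terminals in a linked list, and make each consecutive pair a demand. Then $p_0<n$, and a terminal update changes at most three demands. In the reporting procedure, the pairs in $P$ connect all terminals and every path joins two terminals. The union of the paths is therefore connected, and the output is a tree.
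\end{proof}

\section*{AI Use Statement}
An AI model found the proofs in this paper and wrote the text.

\end{document}
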